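\documentclass[11pt]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathcal{E}}
\newcommand{\ds}{\,\mathrm{d}s}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}

\title[Convergence of the immersed boundary method]{Convergence of the immersed boundary method for an elastic string in a two-dimensional Navier--Stokes fluid}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that Peskin's immersed boundary method converges for the fully coupled motion of a closed elastic string in a periodic two-dimensional viscous fluid. The scheme is the classical fully discrete one, on a staggered or collocated grid of size $h$, with a delta function of width proportional to $h$. As long as the exact solution is smooth on each side of the string, the error is $O(h^{1/2})$ in $H^1$ for the string and in $L^2$ for the velocity. The markers may be arbitrarily dense, the tension may be nonlinear, and nothing is assumed about the regularity of the computed curve. The proof tests the exact equations with enriched grid functions that are transported to the computed curve. A semi-implicit scheme is also analyzed.
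\end{abstract}

\maketitle

\section{Introduction}

The immersed boundary (IB) method was introduced by Peskin to compute blood flow around heart valves \cite{Pes72}. It has become a standard tool for the interaction of fluids with membranes, cells and swimming organisms \cite{Pes02}. The fluid is discretized on a fixed grid and the structure by moving markers. A regularized delta function, a few cells wide, spreads the elastic force to the grid and interpolates the velocity back to the markers.

Whether this method converges is a long-standing question. When the curve and the force on it are \emph{prescribed}, Mori \cite{Mori} proved convergence of the velocity for stationary Stokes flow. Refined estimates are given in \cite{LiuMori}, and a finite element version is treated in \cite{SS}. Beale \cite{Beale} analyzed the related immersed interface method for Navier--Stokes flow with a known boundary motion. For the \emph{coupled} problem, energy stability is studied in \cite{BGH,NFGK}, and error estimates for a linearized model are derived in \cite{AFG}. The two results closest to ours are the following. Tong \cite{Tong} studied the limit of vanishing regularization for a string in Stokes flow, with space and time left continuous. Milewski and Peskin \cite{MP} proved convergence of the scheme for an elastically bound particle in a Navier--Stokes fluid, where the mollification is part of the continuous model. We know of no convergence proof for the coupled nonlinear problem in which the width of the delta function tends to zero with the grid size.

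The obstacle is that the velocity gradient and the pressure jump across a curve that the grid does not resolve. The truncation error next to the curve is of size $h^{-1}$. The gradient of the interpolated velocity has an error of order one at the markers, and this gradient drives the stretching of the string. Moreover, moving the curve by a distance $\eta$ changes the velocity gradient by $\eta^{1/2}$ in $L^2$, so a direct energy estimate does not close.

Our starting point is the analysis of Masri, Kuchta and Riviere \cite{MKR} for 3D--1D diffusion, where a source is likewise carried by an unresolved surface. Building on Gudi \cite{Gudi}, they avoid inserting the exact solution into the scheme. They represent the source by a lift operator and test the exact equation with an enriched discrete function. A trace inequality on the cut cells then controls the remainder at the cost $h^{1/2}$. In the IB method the lift is the spreading operator, but the surface is now unknown. We therefore compose the enriched function with a map that carries the exact curve to a smoothed copy of the computed one. We also compare the discrete velocity with a field whose kink has been moved by this map and removed from a thin layer containing all the markers. The error is measured by a relative energy in the sense of Dafermos \cite{Daf}. Adapting the comparison velocity to the perturbed interface is an idea that Fischer and Hensel \cite{FH} used to prove weak--strong uniqueness for two-phase flow.

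The contributions are as follows.
\begin{itemize}
\item We prove convergence of the classical IB scheme in two dimensions, for Navier--Stokes and for Stokes flow, on any time interval on which the exact solution is piecewise smooth. See Theorem~\ref{thm:main}. No lower bound on the marker spacing is needed.
\item We deduce convergence in the maximum norm and convergence of the velocity gradient in Corollary~\ref{cor:rates}.
\item For a semi-implicit scheme with linear tension, Theorem~\ref{thm:implicit} gives the same estimates without a smallness condition on the ratio of time step to grid size.
\end{itemize}
The model is stated in Section~\ref{sec:model} and the scheme in Section~\ref{sec:scheme}. Section~\ref{sec:error} contains the error analysis, Section~\ref{sec:implicit} treats the semi-implicit scheme, and Section~\ref{sec:conclusion} lists what remains open.

\section{Model problem}\label{sec:model}

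\subsection{Notation}
Let $\Omega=\R^2/\Z^2$ and $S=\R/\Z$. Functions on these sets are identified with their periodic extensions. We write $(\cdot,\cdot)$ and $\|\cdot\|$ for the inner product and norm of $L^2(\Omega)$, and $\|\cdot\|_\infty$ for the maximum norm. The coordinate vectors are $\mathbf e_1,\mathbf e_2$, and $\curl\psi=(\partial_2\psi,-\partial_1\psi)$.

The notation $A\lesssim B$ means $A\le CB$. Here $C$ may depend on the data, the exact solution, the delta function and the constant $C_0$ in \eqref{eq:mesh}. It does not depend on the discretization parameters, nor on the parameters $\eps$ and $\lambda$ of Section~\ref{sec:error}.

\subsection{The immersed string}
Let $\rho\ge0$ be the density and $\nu>0$ the viscosity. The case $\rho=0$ is Stokes flow. The string $X:S\times[0,T]\to\R^2$ has stored energy density $W:\R^2\to\R$ and stress $\sigma:\R^2\to\R^2$. It exerts the force
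\[
F=\partial_s\,\sigma(\partial_sX).
\]
Let $f$ be a bounded body force with zero spatial mean. For all $t\in[0,T]$ and $v\in H^1(\Omega)^2$, the velocity $u$ and the pressure $p$ satisfy
\begin{gather}
\rho(\partial_tu,v)-\rho(u\otimes u,\nabla v)+\nu(\nabla u,\nabla v)-(p,\dv v)=(f,v)+\int_SF\cdot v(X)\ds,\label{eq:weak}\\
\dv u=0,\qquad \partial_tX=u(X,t),\qquad \int_\Omega u=m .\label{eq:kin}
\end{gather}
The mean velocity $m$ is constant. This is automatic if $\rho>0$, and it is a normalization if $\rho=0$. For well-posedness results in the whole plane, see \cite{LT,MRS,TW}. We take the solution as given and make two assumptions.

\smallskip
\noindent\textbf{(A1)} The map $X$ is smooth. For each $t$ it embeds $S$ in $\Omega$, with image $\Gamma(t)$ separating an inner region $\Omega^-(t)$ from an outer region $\Omega^+(t)$. The velocity is continuous. Both $u$ and $p$ are smooth up to the boundary in each of the sets $Q^\pm=\{(x,t):x\in\Omega^\pm(t),\ 0\le t\le T\}$.

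\smallskip
\noindent\textbf{(A2)} There is an open set $\mathcal O$ containing the range of $\partial_sX$ on which $W$ is smooth and $\sigma=\nabla W$. Put $W(b|a)=W(b)-W(a)-\sigma(a)\cdot(b-a)$. There are $c_W,C_W>0$ such that, for all $a,b\in\R^2$,
\[
|\sigma(b)|\le C_W(1+|b|),\qquad W(b|a)\le C_W|b-a|^2,\qquad W(b|a)\ge c_W|b-a|^2\ \text{ if }a\in\mathcal O .
\]

The linear law $W(b)=\frac{k_0}{2}|b|^2$ satisfies (A2). So does the spring $W(b)=\frac{k_0}2(|b|-l_0)^2$, with $\sigma(0)=0$, whenever the exact string is under tension, that is, $|\partial_sX|>l_0$. Indeed, for $a\ne0$,
\[
W(b|a)=\frac{k_0}2|b-a|^2-k_0l_0\Big(|b|-\frac{a\cdot b}{|a|}\Big),\qquad 0\le|b|-\frac{a\cdot b}{|a|}\le\frac{|b-a|^2}{2|a|},
\]
and the upper bound at $a=0$ is immediate.

\section{Immersed boundary formulation}\label{sec:scheme}

\subsection{Grids and discrete spaces}
Let $1/h$ be an integer and $\kappa\in\{1,2\}$. The pressure lives on $G_0=h\Z^2/\Z^2$, and the $i$th velocity component lives on $G_i=G_0+\frac{\kappa h}2\mathbf e_i$. The choice $\kappa=1$ gives the staggered grid, and $\kappa=2$ gives Peskin's collocated grid.

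Let $D_k^\pm$ be the forward and backward difference quotients with step $h$ in the direction $\mathbf e_k$, and let $\Delta_h=\sum_kD_k^-D_k^+$. For grid velocities $\phi=(\phi_1,\phi_2)$ and $\phi'$, set
\[
(\phi,\phi')_h=h^2\sum_i\sum_{g\in G_i}\phi_i(g)\phi_i'(g),\qquad a_h(\phi,\phi')=\sum_k(D_k^+\phi,D_k^+\phi')_h .
\]
The associated norm and seminorm are $\|\cdot\|_h$ and $|\cdot|_{1,h}$, and $\|\cdot\|_{4,h}$ is the discrete $L^4$ norm. The discrete divergence is
\[
\dv_h\phi(q)=\frac1{\kappa h}\sum_i\Big(\phi_i\big(q+\tfrac{\kappa h}2\mathbf e_i\big)-\phi_i\big(q-\tfrac{\kappa h}2\mathbf e_i\big)\Big),\qquad q\in G_0,
\]
and $\nabla_h$ is its negative adjoint. Let $V_h$ be the space of grid velocities with zero mean and $\dv_h\phi=0$.

Let $\mathsf k_1,\mathsf k_2$ be Lipschitz functions on $\R^2$ with compact support whose integer translates sum to one. They define the \emph{kernel interpolant}
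\[
(K\phi)_i(x)=\sum_{g}\phi_i(g)\,\mathsf k_i\Big(\frac{x-g}h\Big),
\]
where $g$ runs over the periodic extension of $G_i$. We use three such interpolants.

The first is the IB interpolation $J$, with $\mathsf k_1=\mathsf k_2=\varphi\otimes\varphi$. Here $\varphi:\R\to\R$ is Lipschitz, has compact support, and satisfies
\begin{equation}\label{eq:moments}
\sum_{l\in\Z}\varphi(z-l)=1,\qquad\sum_{l\in\Z}(z-l)\varphi(z-l)=0\qquad\forall z\in\R .
\end{equation}
Peskin's four-point function and the centered B-splines of degree at least one qualify.

For the other two, let $\beta_0=1_{[-1/2,1/2]}$, $\beta=\beta_0*\beta_0$ and $\tilde\beta=\beta*\kappa^{-1}1_{[-\kappa/2,\kappa/2]}$. The \emph{enriching map} $\E$ has the kernels $(\tilde\beta\otimes\beta,\ \beta\otimes\tilde\beta)$, and $\E'$ has the same kernels in the opposite order. Composite splines of this kind are known to interpolate without creating divergence; see, e.g., \cite{GG}. Functions are sampled on the grid by the averaging operator $\Pi_h$ defined by
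\[
(\Pi_hv,\phi)_h=(v,\E'\phi)\qquad\text{for all grid velocities }\phi .
\]

The markers have labels $s_j=jh_s\in S$, where $1/h_s$ is an integer. For vectors indexed by the markers, $D_s^\pm$ are the one-sided difference quotients, $\langle G,H\rangle=h_s\sum_jG_j\cdot H_j$, and $\|G\|_s^2=\langle G,G\rangle$. When we regard such a vector as a function on $S$, we mean its piecewise linear interpolant.

The time step is $\tau$, and $t_n=n\tau$ for $0\le n\le N_T=\lfloor T/\tau\rfloor$. We fix any $C_0\ge1$ and assume throughout that
\begin{equation}\label{eq:mesh}
h_s\le C_0h,\qquad\tau\le C_0h .
\end{equation}

\subsection{The numerical method}
For marker positions $Y$, the lift $L_h[Y]G$ of a force density $G$ is defined by
\begin{equation}\label{eq:lift}
(L_h[Y]G,\phi)_h=\langle G,J\phi(Y)\rangle\qquad\text{for all grid velocities }\phi .
\end{equation}
This is the usual spreading with the delta function $h^{-2}\varphi(x_1/h)\varphi(x_2/h)$.

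Convection is discretized in conservation form,
\[
N_h(v)_i=\sum_kD_k^-(\hat v_{ik}\check v_{ik}).
\]
Here $\hat v_{ik}(g)$ and $\check v_{ik}(g)$ are any convex combinations of the values of $v_i$ and of $v_k$, respectively, within distance $2h$ of $g$. This covers centered and first-order upwind fluxes. It also covers the skew-symmetric form of \cite{Pes02}, which equals the centered one when $\dv_hv=0$.

Starting from $u_h^0=\Pi_hu(0)$ and $Y_j^0=X(s_j,0)$, the scheme computes $u_h^{n+1}\in m+V_h$, $p_h^{n+1}$ and $Y^{n+1}$ from
\begin{gather}
F_h^n=D_s^-\sigma(D_s^+Y^n),\label{eq:s1}\\
\rho\,\frac{u_h^{n+1}-u_h^n}\tau+\rho N_h(u_h^n)-\nu\Delta_hu_h^{n+1}+\nabla_hp_h^{n+1}=\Pi_hf(t_n)+L_h[Y^n]F_h^n,\label{eq:s2}\\
Y^{n+1}=Y^n+\tau\,Ju_h^{n+1}(Y^n).\label{eq:s3}
\end{gather}

\begin{lemma}[Existence and uniqueness]
The scheme determines $u_h^{n+1}$ and $Y^{n+1}$ uniquely.
\end{lemma}
\begin{proof}
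Every term of \eqref{eq:s2} has zero mean. For the last term this follows from $\sum_j(F_h^n)_j=0$ and \eqref{eq:moments}. Hence \eqref{eq:s2} is equivalent to the equation obtained by testing it with $V_h$. The form $\rho\tau^{-1}(\cdot,\cdot)_h+\nu a_h$ is positive definite on $V_h$.
\end{proof}

\section{Error analysis}\label{sec:error}

We do not compare $u_h$ with $u$ directly. We compare it with a field $w$ that is built from $u$, the current error $e$ of the string, and a layer width $\eps$. The main result is Theorem~\ref{thm:main}.

\subsection{Preliminary lemmas}
Let $\mathcal D(\phi;x,R)$ be the part of the sum $|\phi|_{1,h}^2$ that comes from the periodically extended grid points within distance $R$ of $x$.

\begin{lemma}[Kernel interpolants]
Let $K,K'$ be two of the kernel interpolants above. If $R\ge h$ and $|x-y|\le R$, then
\begin{equation}\label{eq:log}
|K\phi(y)-K'\phi(x)|^2\lesssim\Big(1+\log\frac Rh\Big)\mathcal D(\phi;x,CR),\qquad|\nabla K\phi(y)|^2\lesssim h^{-2}\mathcal D(\phi;x,CR).
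\end{equation}
Moreover,
\begin{equation}\label{eq:stab}
\|K\phi\|\lesssim\|\phi\|_h,\qquad\|\nabla K\phi\|+h^{-1}\|K\phi-K'\phi\|\lesssim|\phi|_{1,h}.
\end{equation}
For $\phi\in V_h$ and $h\le1/2$,
\begin{equation}\label{eq:sob}
\|\phi\|_h\lesssim|\phi|_{1,h},\qquad\|\phi\|_{4,h}^2\lesssim\|\phi\|_h|\phi|_{1,h},\qquad\|\phi\|_\infty^2\lesssim|\log h|\,|\phi|_{1,h}^2 .
\end{equation}
\end{lemma}
\begin{proof}
Kernel interpolants are local and reproduce constants. Thus $|K\phi(y)-K'\phi(x)|$ is controlled by the oscillation of $\phi$ within distance $CR$ of $x$, and $h|\nabla K\phi(y)|$ by its oscillation within distance $Ch$ of $y$.

The discrete Sobolev inequality \cite[Lemma 4.15]{ToW} states that a continuous piecewise bilinear function $v$, on a square of side $R$ made of grid cells, has oscillation at most $C(1+\log(R/h))^{1/2}\|\nabla v\|_{L^2}$. Applied to the bilinear interpolants of $\phi_1$ and $\phi_2$, it gives \eqref{eq:log}.

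The first bound in \eqref{eq:stab} follows from locality. The second follows by integrating \eqref{eq:log} with $R=h$ and $y=x$. Finally, \eqref{eq:sob} consists of the Poincar\'e, Ladyzhenskaya and discrete Sobolev inequalities for the bilinear interpolants, which have zero mean.
\end{proof}

A \emph{local average at $g$} is an integral against a nonnegative weight of mass one that is bounded by $Ch^{-2}$ and supported within distance $Ch$ of $g$.

\begin{lemma}[Enriching map]\label{lem:enrich}
If $\phi\in V_h$, then $\dv\E\phi=0$. If $\dv v=0$, then $\dv_h\Pi_hv=0$, and $\Pi_h$ preserves the mean. There are local averages $\mathcal A_{ik}$ such that, for all $G\in L^2(\Omega)$,
\begin{equation}\label{eq:avg}
(G,\partial_k(\E\phi)_i)=h^2\sum_{g\in G_i}\mathcal A_{ik}G(g)\,D_k^+\phi_i(g).
\end{equation}
Furthermore, $|\Pi_hv|_{1,h}\lesssim\|\nabla v\|$ and
\begin{equation}\label{eq:cons}
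|a_h(\Pi_hv,\phi)-(\nabla v,\nabla\E\phi)|\lesssim h\|\nabla^2v\|\,|\phi|_{1,h},\qquad\|J\Pi_hv-v\|_{W^{1,\infty}}\lesssim h\|v\|_{W^{2,\infty}}.
\end{equation}
\end{lemma}
\begin{proof}
The identity $\tilde\beta'(z)=\kappa^{-1}(\beta(z+\kappa/2)-\beta(z-\kappa/2))$ gives
\begin{align*}
\dv\E\phi(x)&=\sum_q\dv_h\phi(q)\,(\beta\otimes\beta)\Big(\frac{x-q}h\Big),\\
\dv_h\Pi_hv(q)&=-h^{-2}\int_{\R^2}v\cdot\nabla_x\Big[(\tilde\beta\otimes\tilde\beta)\Big(\frac{x-q}h\Big)\Big]\,\mathrm dx .
\end{align*}
The mean is preserved because $\E'$ reproduces constants.

Both $\beta$ and $\tilde\beta$ have the form $\beta_0*b$, where $b\ge0$ is bounded, has compact support and has mass one. Since $(\beta_0*b)'(z)=b(z+\frac12)-b(z-\frac12)$, summation by parts gives \eqref{eq:avg}.

The number $D_k^+(\Pi_hv)_i(g)$ is a local average of $\partial_kv_i$, which proves $|\Pi_hv|_{1,h}\lesssim\|\nabla v\|$. By Poincar\'e's inequality, two local averages of $G$ at $g$ differ by at most $C\|\nabla G\|_{L^2(B(g,Ch))}$. With \eqref{eq:avg}, this gives the first bound in \eqref{eq:cons}. The kernels of $\Pi_h$ are even, so by \eqref{eq:moments} the local operator $J\Pi_h$ reproduces affine fields. Taylor's formula gives the second bound.
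\end{proof}

We next separate the kink of $u$ from its smooth part. Write $u=m+\curl\psi$, with $\psi$ periodic and $\psi(X(0,t),t)=0$. By (A1), $\psi$ is $C^1$ in $x$ and smooth up to the boundary in $Q^\pm$. Let $\psi^{\rm r}$ be a smooth extension of $\psi|_{Q^-}$ to $\Omega\times[0,T]$, and set
\[
U=m+\curl\psi^{\rm r},\qquad\chi=\psi-\psi^{\rm r},\qquad\text{so that}\qquad u=U+\curl\chi .
\]
The field $U$ is smooth. The function $\chi$ vanishes in $Q^-$, and $\chi$, $\nabla\chi$ and $\partial_t\chi$ vanish on $\Gamma(t)$. Consequently
\begin{equation}\label{eq:Ukin}
\partial_tX=U(X,t),
\end{equation}
and $\nabla\chi$ and $\partial_t\chi$ are Lipschitz in $(x,t)$. If $d=d(x,t)$ is the distance to $\Gamma(t)$, then $|\chi|\lesssim d^2$ and $|\nabla\chi|+|\partial_t\chi|\lesssim d$. The higher derivatives of $\chi$ are bounded away from $\Gamma(t)$.

Let $\mathbf n$ be the unit normal to $\Gamma(t)$. Choose $r_0\in(0,1/2)$ so that, for all $t$, the relation $x=X(s,t)+r\mathbf n(s,t)$ defines smooth coordinates for $|r|\le r_0$, with $|r|=d$. Fix three smooth functions:
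\begin{itemize}
\item $\vartheta$, with $\vartheta=0$ on $(-\infty,1]$ and $\vartheta=1$ on $[2,\infty)$;
\item $\zeta$, with compact support in $(-r_0,r_0)$ and $\zeta(0)=1$;
\item $\omega\ge0$, with support in $[-1,1]$ and mass one. We write $\omega_l=l^{-1}\omega(\cdot/l)$.
\end{itemize}
For $0<\eps\le r_0/2$, put
\[
\ell=(d^2+\eps^2)^{1/2},\qquad\chi_\eps=\vartheta(d/\eps)\,\chi .
\]
The function $\chi_\eps$ is smooth, and the product rule gives
\begin{equation}\label{eq:chi}
\begin{gathered}
|\nabla\chi_\eps|\lesssim d,\qquad|\nabla^2\chi_\eps|\lesssim1,\qquad|\nabla^3\chi_\eps|\lesssim1+\eps^{1/2}\ell^{-3/2},\\
|\nabla(\chi_\eps-\chi)|\lesssim\eps,\qquad\|\nabla^2(\chi_\eps-\chi)\|\lesssim\eps^{1/2}.
\end{gathered}
\end{equation}
We extend a function $e:S\to\R^2$ to $\Omega$ by mollifying at the scale $\ell$:
\[
\xi[e](x)=\zeta(r)\,(\omega_\ell*e)(s)\quad\text{for }|r|\le r_0,\qquad\xi[e](x)=0\quad\text{otherwise}.
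\]
We write $\xi=\xi[e]$ and define
\[
\Phi=\mathrm{id}+\xi,\qquad Z=\Phi(X)=X+\omega_\eps*e .
\]
The pair $(e,\eps)$ is called \emph{admissible} if $0<\eps\le r_0/2$ and $\|e\|_{H^1(S)}^2\le\gamma\eps$. The constant $\gamma$ is fixed by the next lemma.

\begin{lemma}[Displacement]\label{lem:disp}
There is $\gamma>0$ such that every admissible pair satisfies $|\nabla\xi|\le1/4$ and $\|e-\omega_\eps*e\|_\infty\le\eps/8$. Moreover,
\begin{equation}\label{eq:xi}
|\xi|\lesssim\eps^{1/2},\qquad|\nabla^k\xi|\lesssim\eps^{1/2}\ell^{1/2-k}\quad(k=1,2,3),\qquad\|\nabla\xi\|+\|\ell\nabla^2\xi\|\lesssim\eps^{1/2}.
\end{equation}
\end{lemma}
\begin{proof}
We have $\partial_l\omega_l=-\partial_s\tilde\omega_l$ with $\tilde\omega(z)=z\omega(z)$, and $|\partial_r^k\ell|\lesssim\ell^{1-k}$. Hence each derivative of order $k\ge1$ of $(\omega_\ell*e)(s)$ in $(s,r)$ is a finite sum of terms $c(r)\,\varpi_\ell*\partial_se$. Here $|c|\lesssim\ell^{1-k}$, and $\varpi$ is a fixed smooth function supported in $[-1,1]$.

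For fixed $r$, Young's inequality bounds $\varpi_\ell*\partial_se$ by $C\|e\|_{H^1(S)}$ in $L^2(S)$, and by $C\ell^{-1/2}\|e\|_{H^1(S)}$ in $L^\infty(S)$. Also $\|\omega_\ell*e\|_\infty\lesssim\|e\|_{H^1(S)}$. This proves \eqref{eq:xi} with $\|e\|_{H^1(S)}$ in place of $\eps^{1/2}$. In particular $|\nabla\xi|\le C\gamma^{1/2}$. Finally,
\[
\|e-\omega_\eps*e\|_\infty\le\eps^{1/2}\|\partial_se\|_{L^2(S)}\le\gamma^{1/2}\eps .
\]
It remains to choose $\gamma\le1/64$ small enough.
\end{proof}

For an admissible pair, $\Phi$ is a diffeomorphism of $\Omega$, and $\Phi^{-1}$ has Lipschitz constant at most $4/3$. The \emph{comparison velocity} is
\begin{equation}\label{eq:w}
w=U+\curl\tilde\chi,\qquad\tilde\chi=\chi_\eps\circ\Phi^{-1}.
\end{equation}
It is smooth and divergence free, and its mean is $m$.

\begin{lemma}[Comparison velocity]\label{lem:w}
Let $(e,\eps)$ be admissible. Then $w=U$ within distance $\eps/2$ of $Z(S)$, and
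\begin{equation}\label{eq:wb}
\|w-u\|_\infty+\|(\nabla w)\circ\Phi-\nabla u\|\lesssim\eps^{1/2},\qquad\|\nabla w\|_\infty\lesssim1,\qquad\|\nabla^2w\|\lesssim\eps^{-1/2}.
\end{equation}
Suppose in addition that, on a time interval, $(e(t),\eps(t))$ is admissible and affine in $t$, with $|\dot\eps|\le1$. Then, for all $v\in H^1(\Omega)^2$,
\begin{equation}\label{eq:wt}
|(\partial_t(w-u),v)|\lesssim\eps^{1/2}\|\nabla v\|+\|\dot e\|_{L^2(S)}\|v\|.
\end{equation}
\end{lemma}
\begin{proof}
If $|y-Z(s)|\le\frac34\eps$, then $|\Phi^{-1}(y)-X(s)|\le\eps$, and so $\tilde\chi(y)=0$. This proves the first claim.

Let $B=(D\Phi)^{-T}$. Then
\[
|B-I|\lesssim|\nabla\xi|,\qquad|\nabla B|\lesssim|\nabla^2\xi|,\qquad|\nabla^2B|\lesssim|\nabla^3\xi|+|\nabla^2\xi|^2 .
\]
The chain rule reads $(\nabla(G\circ\Phi^{-1}))\circ\Phi=B\nabla G$. We apply it three times and use \eqref{eq:chi} and \eqref{eq:xi}:
\begin{align*}
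|(\nabla\tilde\chi)\circ\Phi-\nabla\chi_\eps|&\lesssim d\,|\nabla\xi|\lesssim\eps^{1/2},\\
|(\nabla^2\tilde\chi)\circ\Phi-\nabla^2\chi_\eps|&\lesssim|\nabla\xi|+d\,|\nabla^2\xi|\lesssim1,\\
|(\nabla^3\tilde\chi)\circ\Phi|&\lesssim|\nabla^3\chi_\eps|+|\nabla^2\xi|+d\,(|\nabla^3\xi|+|\nabla^2\xi|^2)\lesssim1+\eps^{1/2}\ell^{-3/2}.
\end{align*}
The middle expression in the second line has $L^2$ norm at most $C\eps^{1/2}$. The last expression in the third line has $L^2$ norm at most $C\eps^{-1/2}$. The functions $\nabla\chi$ and $\nabla U$ are Lipschitz, so composition with $\Phi$ changes them by at most $C\eps^{1/2}$. Together with the second line of \eqref{eq:chi}, this proves \eqref{eq:wb}.

For \eqref{eq:wt}, we write $\partial_t\xi=\xi[\dot e]+\xi'$. The term $\xi'$ collects the time derivatives of $s$, $r$ and $\ell$, all of which are bounded. As in Lemma~\ref{lem:disp},
\[
\|\xi'\|\lesssim\eps^{1/2},\qquad\|\xi[\dot e]\|+\|\ell\,\nabla\xi[\dot e]\|\lesssim\|\dot e\|_{L^2(S)} .
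\]
In the second bound the derivative is put on the mollifier. Differentiating $\tilde\chi\circ\Phi=\chi_\eps$ in time gives $\partial_t(\tilde\chi-\chi)=P_1+P_2$, where
\[
P_1=(\partial_t\chi_\eps-B\nabla\chi_\eps\cdot\xi')\circ\Phi^{-1}-\partial_t\chi,\qquad P_2=-(B\nabla\chi_\eps\cdot\xi[\dot e])\circ\Phi^{-1}.
\]
Since $|\dot\eps|\le1$, we have $|\partial_t(\chi_\eps-\chi)|\lesssim\eps$. As $\partial_t\chi$ is Lipschitz, it follows that $\|P_1\|\lesssim\eps^{1/2}$. Since $|B\nabla\chi_\eps|\lesssim\ell$ and $|\nabla(B\nabla\chi_\eps)|\lesssim1$, we have $\|\nabla P_2\|\lesssim\|\dot e\|_{L^2(S)}$. Now $\partial_t(w-u)=\curl(P_1+P_2)$, and \eqref{eq:wt} follows by integrating the first term by parts.
\end{proof}

The next lemma plays the role of the trace inequality on cut cells in \cite{MKR}. It allows the computed curve to fold or to cross itself.

\begin{lemma}[Trace estimates at the markers]\label{lem:trace}
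There is a constant $M\ge3$ with the following property. Let $Y_j=X(s_j,t)+e_j$, and let $(e,\eps)$ be admissible. Put $L=\log(\eps/h)$, and assume that $\eps\ge Mh$ and $\eps L\le1$. Then
\begin{equation}\label{eq:flat}
J\Pi_hw(Y_j)=J\Pi_hU(Y_j)\qquad\text{for all }j,
\end{equation}
and every $\phi\in V_h$ satisfies
\begin{equation}\label{eq:tr}
\|J\phi(Y)\|_s\lesssim|\phi|_{1,h},\qquad\|D_s^+[J\phi(Y)]\|_s^2\lesssim\eps h^{-2}|\phi|_{1,h}^2 .
\end{equation}
If moreover $|G_j-F(s,t)|\lesssim h$ for all $j$ and all $s\in[s_j,s_{j+1}]$, then
\begin{equation}\label{eq:quad}
\Big|\langle G,J\phi(Y)\rangle-\int_SF\cdot\E\phi(Z)\ds\Big|\lesssim(\eps L)^{1/2}|\phi|_{1,h}.
\end{equation}
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:disp}, $|Y_j-Z(s_j)|\le\eps/8$ and $|\partial_sZ|\le\frac54|\partial_sX|$. By \eqref{eq:mesh}, we can choose $M$ so that
\begin{equation}\label{eq:near}
|Y_j-Z(s)|\le\eps/4\qquad\text{whenever }|s-s_j|\le h_s .
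\end{equation}
We also take $M$ so large that $J\Pi_hv(y)$ depends only on the values of $v$ within distance $Mh/4$ of $y$. Then \eqref{eq:flat} follows from Lemma~\ref{lem:w}.

The curve $Z=\Phi(X)$ is uniformly bi-Lipschitz into $\Omega$. For each grid point $g$, the set $I_g$ of those $s$ for which $Z(s)$ is within distance $C\eps$ of $g$ therefore has measure $|I_g|\lesssim\eps$. By \eqref{eq:log} with $R=\eps$,
\begin{equation}\label{eq:diff}
\sum_j\int_{s_j}^{s_{j+1}}|J\phi(Y_j)-\E\phi(Z(s))|^2\ds\lesssim L\int_S\mathcal D(\phi;Z(s),C\eps)\ds\lesssim\eps L\,|\phi|_{1,h}^2 .
\end{equation}
The trace theorem on $\Gamma(t)$, applied to $(\E\phi)\circ\Phi$, gives $\|\E\phi(Z)\|_{L^2(S)}\lesssim|\phi|_{1,h}$. Together with \eqref{eq:diff}, this proves \eqref{eq:quad} and the first bound in \eqref{eq:tr}.

For $s\in(s_j,s_{j+1})$, the segment from $Y_j$ to $Y_{j+1}$ lies in $B(Z(s),\eps)$ by \eqref{eq:near}. Also $|D_s^+Y_j|\lesssim1+|\partial_se(s)|$. The second bound in \eqref{eq:log} then gives
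\[
\|D_s^+[J\phi(Y)]\|_s^2\lesssim h^{-2}\int_S(1+|\partial_se|^2)\,\mathcal D(\phi;Z(s),C\eps)\ds .
\]
Since $\int_{I_g}(1+|\partial_se|^2)\ds\lesssim\eps$ for every $g$, the proof is complete.
\end{proof}

\subsection{Main result and proof outline}
Let $u^n=\Pi_hu(t_n)$. Since $u$ is Lipschitz, $u^n$ differs from the grid values of $u(t_n)$ by $O(h)$.

\begin{theorem}\label{thm:main}
Assume {\rm(A1)}, {\rm(A2)}, \eqref{eq:moments} and \eqref{eq:mesh}. There are positive constants $h_0$, $c_*$ and $C_*$, independent of $h$, $h_s$ and $\tau$, with the following property. If $h\le h_0$ and $\tau\le c_*h$, then the solution of \eqref{eq:s1}--\eqref{eq:s3} satisfies
\begin{equation}\label{eq:main}
\max_{n\le N_T}\Big(\|Y^n-X(\cdot,t_n)\|_{H^1(S)}^2+\rho\|u_h^n-u^n\|_h^2\Big)+\tau\sum_{n=1}^{N_T}\|u_h^n-u^n\|_h^2\le C_*h .
\end{equation}
\end{theorem}

\begin{proof}
The argument uses two estimates whose proofs are deferred to Section~\ref{sec:details}.

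\emph{Step 1: the layer width.} For a number $\lambda\ge1$ to be chosen, define
\begin{equation}\label{eq:eps}
\eps_0=Mh,\qquad\eps_{n+1}=\eps_n+\lambda\tau\eps_nL_n,\qquad L_n=\log(\eps_n/h)\ge1 .
\end{equation}
Then $L_{n+1}=L_n+\log(1+\lambda\tau L_n)\le(1+\lambda\tau)L_n$. Hence
\[
Mh\le\eps_n\le\Lambda h\quad(n\le N_T),\qquad\Lambda=M^{\exp(\lambda T)} .
\]
We take $h_0$, depending on $\lambda$, so small that $\eps_n\le r_0/2$ and $\lambda\eps_nL_n\le1$ for all $n\le N_T$. Only these two properties and $\eps_n\ge Mh$ are used in Steps 2 and 3. The constants there are thus independent of $\lambda$.

\emph{Step 2: the relative energy.} Let $X_j^n=X(s_j,t_n)$, and set
\begin{gather*}
e^n=Y^n-X^n,\qquad\bar e^n=\int_Se^n\ds,\qquad a^n=D_s^+X^n,\qquad b^n=D_s^+Y^n,\\
\mathcal H^n=h_s\sum_jW(b_j^n|a_j^n),\qquad F_*^n=D_s^-\sigma(a^n).
\end{gather*}
For small $h$, all the $a_j^n$ lie in a fixed compact subset of $\mathcal O$. When $(e^n,\eps_n)$ is admissible, let $w^n$ be the field \eqref{eq:w} for this pair at time $t_n$. Put $w^{-1}=w^0-\tau\partial_tu(0)$, and define
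\[
\phi^n=u_h^n-\Pi_hw^{n-1},\qquad\mathcal Q^n=\frac\rho2\|\phi^n\|_h^2+\mathcal H^n+|\bar e^n|^2 .
\]
By Lemma~\ref{lem:enrich}, $\phi^n\in V_h$. Let $\theta_0=0$, and let $\theta_n=|\phi^n|_{1,h}$ for $n\ge1$.

By (A2) and Poincar\'e's inequality on $S$, there is $\gamma_0\in(0,1]$ such that $\mathcal Q^n\le\gamma_0\eps_n$ implies that $(e^n,\eps_n)$ is admissible. We prove by induction that
\begin{equation}\label{eq:ind}
\mathcal Q^n+\frac\nu2\,\tau\sum_{k=0}^n\theta_k^2\le\gamma_0\eps_n .
\end{equation}
Since $e^0=0$, we have $\Phi=\mathrm{id}$ at $t=0$. So \eqref{eq:chi} and \eqref{eq:mesh} give
\begin{equation}\label{eq:init}
\|\phi^0\|_\infty\lesssim\eps_0 .
\end{equation}
Thus $\mathcal Q^0\lesssim\eps_0^2$, and \eqref{eq:ind} holds for $n=0$ if $h$ is small.

\emph{Step 3: one time step.} Assume that \eqref{eq:ind} holds up to the index $n<N_T$. Testing \eqref{eq:s2} with $\phi\in V_h$ and using \eqref{eq:lift}, we obtain
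\begin{equation}\label{eq:err}
\frac\rho\tau(\phi^{n+1}-\phi^n,\phi)_h+\nu a_h(\phi^{n+1},\phi)=\langle F_h^n-F_*^n,J\phi(Y^n)\rangle+\mathcal R^n(\phi),
\end{equation}
with the residual
\begin{align*}
\mathcal R^n(\phi)={}&(\Pi_hf(t_n),\phi)_h+\langle F_*^n,J\phi(Y^n)\rangle-\nu a_h(\Pi_hw^n,\phi)\\
&-\frac\rho\tau(\Pi_h(w^n-w^{n-1}),\phi)_h-\rho(N_h(u_h^n),\phi)_h .
\end{align*}
Lemmas~\ref{lem:string} and~\ref{lem:res} below show that
\begin{align}
\mathcal H^{n+1}-\mathcal H^n&\le-\tau\langle F_h^n-F_*^n,J\phi^{n+1}(Y^n)\rangle+C\tau\eps_n+C\tau^2\eps_nh^{-2}\theta_{n+1}^2,\label{eq:H}\\
\|e^{n+1}-e^n\|_s&\lesssim\tau(\theta_{n+1}+\eps_n^{1/2}),\label{eq:de}\\
|\mathcal R^n(\phi)|&\lesssim\big((\eps_nL_n)^{1/2}+\eps_n^{1/2}\theta_n\big)|\phi|_{1,h}+\rho\,\theta_n\|\phi\|_h .\label{eq:R}
\end{align}
We take $\phi=\tau\phi^{n+1}$ in \eqref{eq:err} and add \eqref{eq:H}. The terms containing $F_h^n-F_*^n$ cancel, so no bound on the computed force is needed. By \eqref{eq:de} and \eqref{eq:ind},
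\[
|\bar e^{n+1}|^2-|\bar e^n|^2\lesssim\tau\eps_n^{1/2}\theta_{n+1}+\tau\eps_n+\tau^2\theta_{n+1}^2 .
\]
For the last term in \eqref{eq:R}, we use $\rho\|\phi^n\|_h\lesssim\eps_n^{1/2}$ to write
\[
C\tau\rho\,\theta_n\|\phi^{n+1}\|_h\le\frac\rho2\|\phi^{n+1}-\phi^n\|_h^2+C\tau^2\theta_n^2+C\tau\eps_n^{1/2}\theta_n .
\]
The first term on the right is absorbed by the same term arising from $\rho(\phi^{n+1}-\phi^n,\phi^{n+1})_h$. Young's inequality and $\eps_nh^{-2}\ge1$ now give
\begin{equation}\label{eq:step}
\mathcal Q^{n+1}-\mathcal Q^n+\nu\tau\theta_{n+1}^2\le C_1\tau\eps_nL_n+\tau\Big(\frac\nu8+C_1\eps_n^{1/2}+C_1\tau\eps_nh^{-2}\Big)(\theta_n^2+\theta_{n+1}^2).
\end{equation}
The constant $C_1\ge1$ is independent of $\lambda$.

\emph{Step 4: closing the induction.} Choose $\lambda=C_1/\gamma_0$, which fixes $\Lambda$. Then choose $c_*=\nu/(16C_1\Lambda)$, and reduce $h_0$ so that $C_1(\Lambda h_0)^{1/2}\le\nu/16$. The large bracket in \eqref{eq:step} is then at most $\nu/4$. We sum \eqref{eq:step} over the steps $0,\dots,n$ and use $\theta_0=0$ and \eqref{eq:eps}:
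\[
\mathcal Q^{n+1}+\frac\nu2\,\tau\sum_{k=0}^{n+1}\theta_k^2\le\mathcal Q^0+\frac{C_1}\lambda(\eps_{n+1}-\eps_0)\le\gamma_0\eps_{n+1}.
\]
This proves \eqref{eq:ind} for all $n\le N_T$.

Finally, \eqref{eq:wb} and the Lipschitz continuity of $u$ give
\begin{equation}\label{eq:split}
u_h^n-u^n=\phi^n+\Pi_h(w^{n-1}-u(t_n)),\qquad\|w^{n-1}-u(t_n)\|_\infty\lesssim\eps_n^{1/2}.
\end{equation}
The piecewise linear interpolant of $X$ has error $O(h_s)$ in $H^1(S)$. Hence \eqref{eq:main} follows from \eqref{eq:ind}, \eqref{eq:sob} and $\eps_n\le\Lambda h$.
\end{proof}

\begin{corollary}[Maximum norm and gradient]\label{cor:rates}
Under the assumptions of Theorem~\ref{thm:main}, and after enlarging $C_*$,
\begin{gather*}
\max_{n,j}|Y_j^n-X(s_j,t_n)|^2\le C_*h,\\
\tau\sum_{n=1}^{N_T}\|u_h^n-u^n\|_\infty^2\le C_*h|\log h|,\qquad\tau\sum_{n=1}^{N_T}|u_h^n-u^n|_{1,h}^2\le C_*h^{1/2}.
\end{gather*}
\end{corollary}
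\begin{proof}
In this proof, constants may depend on $\Lambda$. The first bound is the embedding $H^1(S)\subset L^\infty(S)$. The second follows from \eqref{eq:split}, \eqref{eq:sob} and \eqref{eq:ind}.

For the third, let $\Phi$ be the map at step $n-1$. By \eqref{eq:wb}, $\nabla w^{n-1}$ is within $Ch^{1/2}$ of $\nabla u(t_{n-1})\circ\Phi^{-1}$ in $L^2$. The latter differs from $\nabla u(t_n)$ by $O(h^{1/2})$ outside a strip of width $Ch^{1/2}$ around $\Gamma(t_n)$, and by $O(1)$ inside that strip. So $\|\nabla(w^{n-1}-u(t_n))\|^2\le Ch^{1/2}$. We conclude with \eqref{eq:split}, \eqref{eq:ind} and Lemma~\ref{lem:enrich}.
\end{proof}

\subsection{Proof details}\label{sec:details}
Throughout this subsection, \eqref{eq:ind} is assumed up to the index $n$. Lemmas~\ref{lem:w} and~\ref{lem:trace} therefore apply at the steps $0,\dots,n$. We write $\eps=\eps_n$, and $\Phi$ and $Z$ refer to step $n$.

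\begin{lemma}[Error of the string]\label{lem:string}
There holds
\begin{equation}\label{eq:eta}
e^{n+1}-e^n=\tau\big(J\phi^{n+1}(Y^n)+\eta^n\big),\qquad\|\eta^n\|_s+\|D_s^+\eta^n\|_s\lesssim\eps^{1/2}.
\end{equation}
Moreover, \eqref{eq:H} and \eqref{eq:de} hold.
\end{lemma}
\begin{proof}
Let $U=U(t_n)$. By \eqref{eq:s3}, \eqref{eq:flat} and \eqref{eq:Ukin}, the identity in \eqref{eq:eta} holds with
\[
\eta^n=(J\Pi_hU-U)(Y^n)+\big(U(Y^n)-U(X^n)\big)+\Big(\partial_tX(t_n)-\frac{X^{n+1}-X^n}\tau\Big).
\]
By \eqref{eq:cons}, the first term is $O(h)$ and its difference quotient is at most $Ch|b_j^n|$. Note that $\|b^n\|_s\lesssim1$. The third term and its difference quotient are $O(\tau)$. The second term is at most $C|e_j^n|$, and its difference quotient equals
\[
\int_0^1\Big(\nabla U(Y_j^n+yh_sb_j^n)\,b_j^n-\nabla U(X_j^n+yh_sa_j^n)\,a_j^n\Big)\,\mathrm dy .
\]
This is bounded by $C(|b_j^n-a_j^n|+\|e^n\|_\infty)$. This proves \eqref{eq:eta}, and \eqref{eq:de} follows from \eqref{eq:tr}.

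Fix $j$, and abbreviate $a=a_j^n$, $a'=a_j^{n+1}$, $b=b_j^n$ and $b'=b_j^{n+1}$. Put
\[
z=(b'-a')-(b-a)=D_s^+(e^{n+1}-e^n)_j .
\]
The definition of $W(\cdot|\cdot)$ gives the identity
\begin{align*}
W(b'|a')-W(b|a)={}&W(b'|b)-W(a'|a)+(\sigma(b)-\sigma(a))\cdot z-(\sigma(a')-\sigma(a))\cdot z\\
&+(\sigma(b)-\sigma(a))\cdot(a'-a)-(\sigma(a')-\sigma(a))\cdot(b-a).
\end{align*}
Since $|a'-a|\lesssim\tau$, assumption (A2) gives $W(b'|b)\le C(|z|^2+\tau^2)$ and $W(a'|a)\ge0$. We also have
\[
|\sigma(b)-\sigma(a)|\lesssim|b-a|,\qquad|\sigma(b)-\sigma(a)-\nabla^2W(a)(b-a)|\lesssim|b-a|^2 .
\]
For small $|b-a|$ this is Taylor's formula, and otherwise it follows from the linear growth of $\sigma$. As $\nabla^2W(a)$ is symmetric, the second line of the identity is at most $C(\tau|b-a|^2+\tau^2|b-a|)$. Altogether,
\[
W(b'|a')-W(b|a)\le(\sigma(b)-\sigma(a))\cdot z+C\big(|z|^2+\tau|b-a|^2+\tau^2\big).
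\]
We multiply by $h_s$, sum over $j$, and insert \eqref{eq:eta}. Summation by parts gives
\[
\langle\sigma(b^n)-\sigma(a^n),D_s^+[J\phi^{n+1}(Y^n)]\rangle=-\langle F_h^n-F_*^n,J\phi^{n+1}(Y^n)\rangle .
\]
By \eqref{eq:tr} and \eqref{eq:eta}, $\|z\|_s^2\lesssim\tau^2\eps h^{-2}\theta_{n+1}^2+\tau^2\eps$. The remaining terms are at most $C\tau\eps$, because $\|b^n-a^n\|_s^2\lesssim\eps$ and $\tau\lesssim\eps$. This proves \eqref{eq:H}.
\end{proof}

The following lemma replaces the consistency of the scheme.

\begin{lemma}[The weak form on the displaced curve]\label{lem:weak}
Let $v\in H^1(\Omega)^2$ be divergence free. At time $t_n$,
\[
\Big|(f-\rho\partial_tu,v)+\int_SF\cdot v(Z)\ds-(\nu\nabla w^n-\rho u\otimes u,\nabla v)\Big|\lesssim\eps^{1/2}\|\nabla v\| .
\]
\end{lemma}
\begin{proof}
We test \eqref{eq:weak} with $v\circ\Phi$. With the bounded tensor $\Sigma=\nu\nabla u-\rho u\otimes u-pI$, this gives
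\[
(f-\rho\partial_tu,v\circ\Phi)+\int_SF\cdot v(Z)\ds=\big(\Sigma,((\nabla v)\circ\Phi)\,D\Phi\big).
\]
Each of the following four replacements costs at most $C\eps^{1/2}\|\nabla v\|$.

First, replace $v\circ\Phi$ by $v$ on the left. The maps $\mathrm{id}+y\xi$ with $0\le y\le1$ are uniformly bi-Lipschitz, so $\|v\circ\Phi-v\|\lesssim\|\xi\|_\infty\|\nabla v\|$.

Second, replace $D\Phi$ by $I$, using $\|\nabla\xi\|\lesssim\eps^{1/2}$. The pressure then drops out, since $(\dv v)\circ\Phi=0$.

Third, replace $\nu\nabla u-\rho u\otimes u$ by $\tilde\Sigma\circ\Phi$, where $\tilde\Sigma=\nu\nabla w^n-\rho u\otimes u$. Here we use \eqref{eq:wb} and the Lipschitz continuity of $u$.

Fourth, replace $(\tilde\Sigma\circ\Phi,(\nabla v)\circ\Phi)$ by $(\tilde\Sigma,\nabla v)$. This is a change of variables, with $\tilde\Sigma$ bounded and $|\det D\Phi-1|\lesssim|\nabla\xi|$.
\end{proof}

\begin{lemma}[Bound on the residual]\label{lem:res}
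Estimate \eqref{eq:R} holds for all $\phi\in V_h$.
\end{lemma}
\begin{proof}
Let $v=\E\phi$ and $v'=\E'\phi$. With the exact solution evaluated at $t_n$, we split $\mathcal R^n(\phi)=\mathcal R_0+\dots+\mathcal R_5$, where
\begin{align*}
\mathcal R_0&=(f-\rho\partial_tu,v)+\int_SF\cdot v(Z)\ds-(\nu\nabla w^n-\rho u\otimes u,\nabla v),\\
\mathcal R_1&=\langle F_*^n,J\phi(Y^n)\rangle-\int_SF\cdot v(Z)\ds,\\
\mathcal R_2&=\nu(\nabla w^n,\nabla v)-\nu a_h(\Pi_hw^n,\phi),\\
\mathcal R_3&=(f-\rho\partial_tu,v'-v),\\
\mathcal R_4&=\rho\big(\partial_tu-\tau^{-1}(w^n-w^{n-1}),v'\big),\\
\mathcal R_5&=-\rho(N_h(u_h^n),\phi)_h-\rho(u\otimes u,\nabla v).
\end{align*}
Since $\dv v=0$, Lemma~\ref{lem:weak} and \eqref{eq:stab} give $|\mathcal R_0|\lesssim\eps^{1/2}|\phi|_{1,h}$. Since $(F_*^n)_j=F(s_j,t_n)+O(h_s)$, estimate \eqref{eq:quad} gives $|\mathcal R_1|\lesssim(\eps L_n)^{1/2}|\phi|_{1,h}$. By \eqref{eq:cons}, \eqref{eq:wb} and \eqref{eq:stab},
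\[
|\mathcal R_2|+|\mathcal R_3|\lesssim(h\eps^{-1/2}+h)|\phi|_{1,h}\lesssim\eps^{1/2}|\phi|_{1,h}.
\]

For $n=0$, we have $\mathcal R_4=0$ by the choice of $w^{-1}$. For $n\ge1$, we interpolate $(e^{n-1},\eps_{n-1})$ and $(e^n,\eps_n)$ linearly on $[t_{n-1},t_n]$. The intermediate pairs are admissible because $\|\cdot\|_{H^1(S)}^2$ is convex. Also $0\le\dot\eps=\lambda\eps_{n-1}L_{n-1}\le1$. If $w(t)$ is the corresponding comparison velocity, then
\[
\mathcal R_4=\frac\rho\tau\int_{t_{n-1}}^{t_n}\Big((\partial_tu(t_n)-\partial_tu(t),v')-(\partial_t(w-u)(t),v')\Big)\,\mathrm dt .
\]
We have $\partial_tu=\partial_tU+\curl\partial_t\chi$, with $\partial_t\chi$ Lipschitz in $t$. The first term of the integrand is therefore at most $C\tau\|v'\|_{H^1}$. For the second term we use \eqref{eq:wt}. By \eqref{eq:de} at step $n-1$, $\|\dot e\|_{L^2(S)}\lesssim\theta_n+\eps^{1/2}$. With \eqref{eq:stab} and \eqref{eq:sob}, we obtain
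\[
|\mathcal R_4|\lesssim\eps^{1/2}|\phi|_{1,h}+\rho\,\theta_n\|\phi\|_h .
\]

Finally, let $\hat u_{ik}$ and $\check u_{ik}$ be the convex combinations formed from $u_h^n$. Summation by parts and \eqref{eq:avg} give
\[
\mathcal R_5=\rho h^2\sum_{i,k}\sum_{g\in G_i}\big(\hat u_{ik}\check u_{ik}-\mathcal A_{ik}(u_iu_k)\big)(g)\,D_k^+\phi_i(g).
\]
Let $\mu(g)$ be the largest absolute value of a component of $\phi^n$ within distance $2h$ of $g$. We have $u_h^n=\phi^n+\Pi_hw^{n-1}$ and, by \eqref{eq:wb}, $\|w^{n-1}-u(t_n)\|_\infty\lesssim\eps^{1/2}$. Since $u$ is Lipschitz, the bracket above is at most $C(\eps^{1/2}+\mu+\mu^2)$. Hence
\[
|\mathcal R_5|\lesssim\rho\big(\eps^{1/2}+\|\phi^n\|_h+\|\phi^n\|_{4,h}^2\big)|\phi|_{1,h}\lesssim\eps^{1/2}(1+\theta_n)|\phi|_{1,h}.
\]
The last inequality uses \eqref{eq:sob} and \eqref{eq:ind} if $n\ge1$, and \eqref{eq:init} if $n=0$. Adding the six bounds proves \eqref{eq:R}.
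\end{proof}

\section{Extension to a semi-implicit scheme}\label{sec:implicit}

Let $W(b)=\frac{k_0}2|b|^2$. As in \cite{BGH,NFGK}, we keep spreading and interpolation at $Y^n$, but replace \eqref{eq:s1} by
\begin{equation}\label{eq:imp}
F_h^n=k_0D_s^-D_s^+Y^{n+1}.
\end{equation}
Eliminating $Y^{n+1}$ adds the nonnegative form $\tau k_0\langle D_s^+[Ju_h^{n+1}(Y^n)],D_s^+[J\phi(Y^n)]\rangle$ to the equation for the velocity. Each step is therefore uniquely solvable.

\begin{theorem}\label{thm:implicit}
Assume {\rm(A1)}, \eqref{eq:moments} and \eqref{eq:mesh}. For $h\le h_0$, the scheme \eqref{eq:imp}, \eqref{eq:s2}, \eqref{eq:s3} satisfies the estimates of Theorem~\ref{thm:main} and Corollary~\ref{cor:rates}. No further restriction on $\tau$ is needed.
\end{theorem}
\begin{proof}
We follow the proof of Theorem~\ref{thm:main} with $F_*^n=k_0D_s^-D_s^+X^{n+1}$. This vector still equals $F(s_j,t_n)+O(h)$. Hence \eqref{eq:err}, \eqref{eq:de}, \eqref{eq:R} and \eqref{eq:eta} are unchanged.

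Now $\mathcal H^n=\frac{k_0}2\|D_s^+e^n\|_s^2$. With $z=D_s^+(e^{n+1}-e^n)$, identity \eqref{eq:eta} gives
\begin{align*}
\mathcal H^{n+1}-\mathcal H^n&=k_0\langle D_s^+e^{n+1},z\rangle-\frac{k_0}2\|z\|_s^2\\
&=-\tau\langle F_h^n-F_*^n,J\phi^{n+1}(Y^n)\rangle+\tau k_0\langle D_s^+e^n+z,D_s^+\eta^n\rangle-\frac{k_0}2\|z\|_s^2 .
\end{align*}
By Young's inequality, the sum of the last two terms is at most $C\tau\eps_n$. So \eqref{eq:H} holds without its last term, and \eqref{eq:step} holds with $\tau$ in place of $\tau\eps_nh^{-2}$. Since $\tau\le C_0h$, the large bracket in \eqref{eq:step} is at most $\nu/4$ for small $h$. The rest of the proof is the same.
\end{proof}

\section{Conclusions}\label{sec:conclusion}

The immersed boundary method converges for the coupled motion of a closed elastic string in a periodic two-dimensional fluid, for as long as the exact solution is piecewise smooth. The proof needs only the adjointness of spreading and interpolation, two moment conditions on the delta function, and markers that are not too sparse.

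Several questions remain open. We do not claim that the order $1/2$ is sharp. Computations typically show first order for the markers and the velocity, and such rates are known, up to logarithms, when the curve and force are prescribed \cite{Mori,LiuMori}. Our constants are not meant to be realistic, since $\Lambda$ grows doubly exponentially in $T$. Finally, the argument uses the embedding $H^1(S)\subset L^\infty(S)$ and the logarithmic bound \eqref{eq:log}. Both fail for a membrane in three dimensions, and that case is not covered here.

\end{document}
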